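\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\fd}{\operatorname{fd}}

\begin{document}

\title[Subword complexity and undecidability]{Subword complexity, sets of primes and undecidable expansions of Presburger arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03B25, 03C45, 03F30, 68R15, 11N35}
\keywords{Decidability, Presburger arithmetic, Subword complexity, Primes}

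\begin{abstract}
We show that $\Th(\Nn,+,X)$ is undecidable for every set $X\subseteq\Nn$ whose subword complexity is at least $\exp(L^{\varepsilon})$ for some $\varepsilon>0$ and infinitely many lengths $L$. It follows, with no unproved hypothesis, that this theory is undecidable for every set of primes with divergent reciprocal sum, and for the sums of two squares. We also show that every set of primes of positive upper relative density defines multiplication together with addition, and that no weaker upper density condition suffices.
\end{abstract}

\maketitle

\section{Introduction}

Presburger arithmetic $\Th(\Nn,+)$ is decidable, and it remains so after naming certain sets $X\subseteq\Nn$. Examples are automatic sets \cite{BHMV}, sparse regular sets such as the factorials \cite{Sem}, and characteristic Sturmian words of quadratic slope \cite{Sturm}. Other sets destroy decidability. The squares define multiplication, while the powers of $2$ together with the powers of $3$ give an undecidable theory \cite{HS} without defining it \cite{Schulz}. The older results are surveyed in \cite{Bes}.

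The general problem is to tell for which $X$ the theory $\Th(\Nn,+,X)$ is decidable. Karimov, Nieuwveld and Ouaknine \cite[Problem 1]{KNO} point out that the known answers cover only a few isolated families. They develop a method for proving undecidability when a sequence is known to realize every finite pattern of a suitable kind.

A central test case has been the set $\Pp$ of primes. Assuming Dickson's conjecture (D) on simultaneous prime values of linear forms, Bateman, Jockusch and Woods \cite{BJW} defined multiplication in $(\Nn,+,\Pp)$, and Boffa \cite{Boffa} did the same for the primes in an arithmetic progression. Under the same conjecture, Kaplan and Shelah \cite{KS} proved that the unordered structure $(\Zz,+,1,\Pp\cup-\Pp)$ is decidable and supersimple. Recently Nieuwveld \cite{Nie} proved unconditionally that $\Th(\Nn,+,\Pp)$ is undecidable, leaving the definability of multiplication open.

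Here we show that undecidability follows from a count alone. It is enough to know that $X$ has many local patterns, without knowing which ones they are. Identify $X$ with its characteristic word, and call a finite block of consecutive letters of this word a \emph{factor} of $X$. The \emph{subword complexity} $p_X(L)$ is the number of distinct factors of length $L$. To deal with thin sets, we also write $p_X(L,n)$ for the number of factors of length at most $L$ with at most $n$ ones.

Say that a structure \emph{defines all finite relations} if for every $r$ there are formulas $\delta(u,\bar w)$ and $\psi(u_1,\dots,u_r,\bar w)$ with the following properties. Every instance of $\delta$ defines a finite set, and every finite nonempty set with an $r$-ary relation is isomorphic, for some $\bar w$, to the set defined by $\delta$ with the relation defined on it by $\psi$.

\begin{thm}\label{thm:main}
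Let $X\subseteq\Nn$. Suppose that $p_X(L)\geq\exp(L^{\varepsilon})$ for some $\varepsilon>0$ and infinitely many $L$, or more generally that the following holds.
\begin{itemize}
\item[$\star_X$] There is $\varepsilon>0$ such that for every $K$ there are $L\geq3$ and $n\geq1$ with
\[
\log p_X(L,n)\geq n^{\varepsilon}+(\log L)^{K}.
\]
\end{itemize}
Then $(\Nn,+,X)$ defines all finite relations. Its theory is undecidable and has the $r$-independence property for every $r$.
\end{thm}

The first hypothesis implies $\star_X$ on taking $n=L$ and halving $\varepsilon$. The theorem extends to definable families, so it restricts every decidable expansion of Presburger arithmetic (Remark \ref{rem:families}). The order on $\Nn$ is essential: the square-free integers have exponential complexity, yet they give a decidable expansion of $(\Zz,+)$ \cite{BT}.

A condition like $\star_X$ can be checked by an upper bound sieve, and upper bounds pass to subsets. This gives results about arbitrary sets of primes, about which (D) says nothing.

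\begin{thm}\label{thm:sifted}
Let $X$ be a set of primes or a set of sums of two squares. Suppose that for every $\delta>0$ there are arbitrarily large $x$ with
\[
|X\cap[1,x]|\geq x\exp\left(-(\log x)^{\delta}\right).
\]
Then $\star_X$ holds, and so $\Th(\Nn,+,X)$ is undecidable.
\end{thm}

This applies whenever $\sum_{u\in X,\,u>0}1/u=\infty$, since then $|X\cap[1,x]|\geq x/(\log x)^2$ for arbitrarily large $x$. It also applies to the primes $p$ for which $p+2$ has at most two prime factors \cite{Chen}. Some much thinner sets are within reach too, such as the primes with a missing decimal digit (Proposition \ref{prop:digits}).

Defining multiplication takes more, and we find the exact upper density that forces it.

\begin{thm}\label{thm:mult}
\leavevmode
\begin{enumerate}
\item If $X\subseteq\Pp$ and $\limsup_{x\to\infty}|X\cap[1,x]|/\pi(x)>0$, then multiplication is definable in $(\Nn,+,X)$ without parameters.
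\item For every positive function $\eta(x)\to0$ there is $X\subseteq\Pp$ such that $|X\cap[1,x]|\geq\eta(x)\pi(x)$ for arbitrarily large $x$ and multiplication is not definable in $(\Nn,+,X)$.
\end{enumerate}
\end{thm}

Part (1) contains the definability theorems of \cite{BJW} and \cite{Boffa} with (D) removed. Part (2), with $\eta(x)=1/\log x$, shows that Theorems \ref{thm:main} and \ref{thm:sifted} cannot be improved to give multiplication. We do not know whether the threshold in Theorem \ref{thm:main} is sharp. In particular, we leave open whether superpolynomial complexity already implies undecidability.

The difficulty in Theorem \ref{thm:main} is the following. A large family of words shatters a large set of positions, but that set need not be definable, and the letters outside it are not under our control. We therefore compare pairs of translates of $X$ and look only at the first place in an interval where they differ. We make two translates separate at a chosen place, agree again on the next interval, and repeat this as often as we wish. This is possible along a chain of shrinking intervals, each carrying far more information than all the later ones together (Proposition \ref{prop:main}).

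Several ingredients come from earlier work. The counting lemma we start from is due to Anstee, R\'onyai and Sali \cite{ARS}. The passage from order patterns to undecidability follows \cite{HS,KNO}. Reading information off the discrepancy between two runs of consecutive primes is Nieuwveld's idea \cite{Nie}. Lemma \ref{lem:recurrence} is a variant of his two-run lemma and of the count of Hildebrand and Maier \cite{HM} behind it. Factors of $\Pp$ were counted by sieve methods in \cite{KLZ,SP}.

Throughout, intervals are intervals of integers, and $\log$ is the natural logarithm.

\section{First differences}

In this section we turn $\star_X$ into a supply of prescribed order patterns. We begin with three simple facts.

For a finite set $E$ of integers, let $2^E$ be the set of functions $E\to\{0,1\}$. For distinct $\sigma,\tau\in2^E$, their \emph{first difference} $\fd(\sigma,\tau)$ is the least point at which they differ.

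\begin{rem}\label{rem:branch}
If $R\subseteq2^E$ and $B$ is the set of first differences of pairs from $R$, then $|R|\leq2^{|B|}$. Indeed, restriction to $B$ is injective on $R$.
\end{rem}

The \emph{scale} of a pair of integers $y<y'$ is $\lfloor\log_2(y'-y)\rfloor$.

\begin{rem}\label{rem:scales}
A set of $2^s$ integers contains pairs of $s$ different scales.
\end{rem}

\begin{proof}
A finite set of integers has a subset with at least half as many elements and at most half the diameter. Iterating gives $s$ sets, each with at least two elements, whose extreme pairs have strictly decreasing scales.
\end{proof}

Say that $\cF\subseteq2^{[0,L)}$ \emph{order-shatters} $D\subseteq[0,L)$ if there are words $f_\sigma\in\cF$, for $\sigma\in2^D$, such that
\begin{equation}\label{eq:shatter}
f_\sigma\neq f_\tau\quad\text{and}\quad\fd(f_\sigma,f_\tau)=\fd(\sigma,\tau)\qquad\text{whenever }\sigma\neq\tau.
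\end{equation}
Up to reversing the order, this notion and the next lemma are from \cite{ARS}. We include the short proof.

\begin{lem}\label{lem:shatter}
A family $\cF\subseteq2^{[0,L)}$ order-shatters at least $|\cF|$ sets. Hence, if $\cF\neq\emptyset$, it order-shatters some $D$ with $(L+1)^{|D|}\geq|\cF|$.
\end{lem}

\begin{proof}
We use induction on $L$, the case $L=0$ being trivial. Let $\cF_0$ and $\cF_1$ consist of the words in $\cF$ beginning with $0$ and $1$ respectively, regarded as words on $[1,L)$. A set $D$ order-shattered by either of them is order-shattered by $\cF$. If $D$ is order-shattered by both, then $\cF$ also order-shatters $D\cup\{0\}$. This gives at least $|\cF_0|+|\cF_1|$ sets. For the last assertion, note that $[0,L)$ has at most $(L+1)^d$ subsets of size at most $d$.
\end{proof}

Given $t_1,\dots,t_6\in\Nn$, put
\[
\Delta_a=\{u\in\Nn\mid\text{exactly one of }t_{2a-1}+u,\ t_{2a}+u\text{ lies in }X\}\qquad(a=1,2,3).
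\]
In the next proposition $\Delta_1$ and $\Delta_2$ carry the information, and $\Delta_3$ separates its pieces.

\begin{prop}\label{prop:main}
Assume $\star_X$, and let $c_1,\dots,c_m$ be positive integers. There are $t_1,\dots,t_6\in\Nn$ and a partition of an initial segment of $\Nn$ into finite intervals $J_1<\dots<J_{2m}$ such that:
\begin{enumerate}
\item For odd $i$, the interval $J_i$ meets $\Delta_3$ but neither $\Delta_1$ nor $\Delta_2$.
\item For even $i$, the interval $J_i$ meets $\Delta_1$ and $\Delta_2$ but not $\Delta_3$.
\item The numbers $d_j=\min(\Delta_2\cap J_{2j})-\min(\Delta_1\cap J_{2j})$ are positive, and $c_j<c_k$ implies $d_j<d_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varepsilon$ be as in $\star_X$, and put $\theta=\varepsilon/2$, $s=\max_jc_j$ and $M=2m$. We may assume that $\varepsilon\leq1$. Define integers $a_1<\dots<a_{M+1}$ and $\beta$ by
\[
a_1=0,\qquad a_{i+1}=1+\left\lceil(a_i+s+5)/\theta\right\rceil,\qquad\beta=a_{M+1}+s+3.
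\]
We first find a range in which factors with fewer ones are much less numerous.

\begin{claim}\label{claim:range}
There are positive integers $L,N$ such that the following hold, where $\ell=\lceil\log_2(L+1)\rceil$, $H(k)=\log_2p_X(L,k)$ and $h=H(N)$.
\begin{enumerate}
\item[(a)] $\ell\geq2^{s+3}+M6^{M+1}$, and $h,N\geq\ell^{\beta}$.
\item[(b)] $H(k)\leq h(k/N)^{\theta}$ for all real $k$ with $1\leq k\leq N$.
\end{enumerate}
\end{claim}

\begin{proof}
Take $L,n$ from $\star_X$ for a large $K$, and let $N$ maximize $H(k)/k^{\theta}$ over $k\in\{1,\dots,n\}$. Since $H(k)=H(\lfloor k\rfloor)$, we get (b). As $H(n)\geq n^{2\theta}$,
\[
h\geq\frac{h}{N^{\theta}}\geq\frac{H(n)}{n^{\theta}}\geq H(n)^{1/2}\geq(\log L)^{K/2}.
\]
Now $h\leq L+1$ and $\log L\geq\log3>1$, so $L\to\infty$ as $K\to\infty$. Thus $h\geq\ell^{K/4}$ for large $K$. A factor is determined by its length and the positions of its ones, so $h\leq(N+1)\ell$. Hence (a) holds for large $K$.
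\end{proof}

For some $L'\leq L$, the family of factors of length $L'$ with at most $N$ ones has at least $2^{h-\ell}$ members. By Lemma \ref{lem:shatter} it order-shatters a set $D\subseteq[0,L')$ with $|D|\geq h/\ell-1$. Fix factors $f_\sigma$ ($\sigma\in2^D$) in this family satisfying \eqref{eq:shatter}.

Cut $D$ into \emph{groups} of $2^s$ consecutive elements, discarding any remainder. By (a) there are at least $h/\ell^2$ groups. By Remark \ref{rem:scales} each group contains pairs of $s$ different scales, and all scales lie in $[0,\ell)$. So there are $e_1<\dots<e_s$ such that at least $h/\ell^{s+2}$ groups contain pairs of each of the scales $e_1,\dots,e_s$.

Let $G$ be the largest power of $\ell$ not exceeding $h/\ell^{s+2}$. Keep $G$ of these groups, and partition $[0,L')$ into $G$ intervals, called \emph{cells}, each containing exactly one kept group. Put $g_i=G\ell^{-a_i}$ for $1\leq i\leq M+1$. Since $G>h/\ell^{s+3}\geq\ell^{a_{M+1}}$, the $g_i$ are positive integers, and $g_i\geq\ell$ for $i\leq M$.

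\begin{claim}\label{claim:intervals}
There are intervals $[0,L')=A_1\supseteq\dots\supseteq A_{M+1}$ and a set $\Lambda\subseteq2^D$ with the following properties, where $x_i=\min A_i$ and $J_i=[x_i,x_{i+1})$.
\begin{enumerate}
\item[(c)] For $i\leq M$, the interval $J_i$ contains at least $g_i/2$ kept groups.
\item[(d)] The proportion of elements of $2^D$ outside $\Lambda$ is at most $2^{-M-1}$.
\item[(e)] For $i\leq M$, the words $f_\tau$ with $\tau\in\Lambda$ have at most $2^{g_i/\ell^2}$ different restrictions to $A_{i+1}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $w(A)$ be the average, over $\tau\in2^D$, of the number of ones of $f_\tau$ in $A$. Thus $w(A_1)\leq N$. We choose each $A_i$ to be a union of $g_i$ consecutive cells.

Given $A_i$, split it into $b=g_i/g_{i+1}\geq\ell$ blocks of $g_{i+1}$ cells. Among the last $\lfloor b/2\rfloor$ blocks, let $A_{i+1}$ be one on which $w$ is least. At least half of the cells of $A_i$ lie to the left of $A_{i+1}$, which gives (c). Also $w(A_{i+1})\leq3w(A_i)/b$, so that $w(A_i)\leq3^{M}N\ell^{-a_i}$ for all $i$.

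For $2\leq i\leq M+1$ put $k_i=N\ell^{1-a_i}$, so that $1\leq k_i\leq N$. Let $\Lambda$ be the set of $\tau$ such that $f_\tau$ has at most $k_i$ ones in $A_i$ for each of these $i$. By Markov's inequality, the proportion outside $\Lambda$ is at most $M3^M/\ell\leq2^{-M-1}$. This is (d).

If $\tau\in\Lambda$, the restriction of $f_\tau$ to $A_{i+1}$ is a factor of $X$ with at most $k_{i+1}$ ones. By (b),
\[
H(k_{i+1})\leq h\ell^{-\theta(a_{i+1}-1)}\leq h\ell^{-a_i-s-5}\leq g_i/\ell^2,
\]
and (e) follows.
\end{proof}

Call a sextuple $(f^1,\dots,f^6)$ of words on $[0,L')$ \emph{correct on} $J_i$ if it behaves as follows.
\begin{itemize}
\item If $i$ is odd, then $f^1=f^2$, $f^3=f^4$ and $f^5\neq f^6$ on $J_i$.
\item If $i=2j$, then $f^1\neq f^2$, $f^3\neq f^4$ and $f^5=f^6$ on $J_i$. Moreover, if $y$ and $y'$ are the first points of $J_i$ at which $f^1,f^2$ and $f^3,f^4$ differ respectively, then $y<y'$ and this pair has scale $e_{c_j}$.
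\end{itemize}
This depends only on the restrictions of the six words to $J_i$. It is enough to find a sextuple of factors that is correct on all of $J_1,\dots,J_M$, since we may then let $t_a$ be a position at which $f^a$ occurs in $X$.

Put $D_i=D\cap[0,x_i)$. Call $\sigma\in2^{D_i}$ \emph{good at stage $i$} if the proportion of its extensions to $D$ that lie outside $\Lambda$ is at most $2^{i-M-2}$. By (d), the empty function is good at stage $1$. So the following claim, for $i=1$, finishes the proof.

\begin{claim}
Let $1\leq i\leq M+1$, and let $\sigma\in2^{D_i}$ be good at stage $i$. Then $\sigma$ has extensions $\tau_1,\dots,\tau_6\in\Lambda$ such that $(f_{\tau_1},\dots,f_{\tau_6})$ is correct on $J_i,\dots,J_M$.
\end{claim}

\begin{proof}
We use downward induction on $i$. For $i=M+1$ we only need one extension in $\Lambda$, and it exists because $\sigma$ is good.

Let $i\leq M$ and $E=D\cap J_i$, so that $D_{i+1}=D_i\cup E$. By Markov's inequality, $\sigma\cup\rho$ is good at stage $i+1$ for at least half of the $\rho\in2^E$. For each such $\rho$, the induction hypothesis gives extensions $\tau_1^{\rho},\dots,\tau_6^{\rho}\in\Lambda$ of $\sigma\cup\rho$ whose words are correct on $J_{i+1},\dots,J_M$. Colour $\rho$ by the sextuple of restrictions of these words to $A_{i+1}$. By (e), some colour class $R$ satisfies
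\[
|R|\geq2^{|E|-1-6g_i/\ell^2}.
\]
Let $B\subseteq E$ be the set of first differences of pairs from $R$. By Remark \ref{rem:branch}, and since $g_i\geq\ell\geq5$,
\[
|E\setminus B|\leq1+6g_i/\ell^2<g_i/2.
\]
By (c), some kept group is contained in $B$. We now choose $\rho_1,\dots,\rho_6\in R$.

\emph{Case 1: $i$ is odd.} Take $\rho_1=\rho_2$, $\rho_3=\rho_4$ and $\rho_5\neq\rho_6$. This is possible as $B\neq\emptyset$.

\emph{Case 2: $i=2j$.} The group inside $B$ contains a pair $y<y'$ of scale $e_{c_j}$. Take $\fd(\rho_1,\rho_2)=y$, $\fd(\rho_3,\rho_4)=y'$ and $\rho_5=\rho_6$.

In both cases put $\tau_a=\tau_a^{\rho_a}$ for $a=1,\dots,6$. All the $\rho_a$ have the same colour, so on $A_{i+1}$ the sextuple $(f_{\tau_1},\dots,f_{\tau_6})$ coincides with the one attached to $\rho_1$. It is therefore correct on $J_{i+1},\dots,J_M$, which are contained in $A_{i+1}$.

It remains to look at $J_i$. If $\rho_a=\rho_b$, then $\tau_a$ and $\tau_b$ agree on $D_{i+1}$, so by \eqref{eq:shatter} the words $f_{\tau_a}$ and $f_{\tau_b}$ agree on $[0,x_{i+1})$. If $\rho_a\neq\rho_b$, then \eqref{eq:shatter} gives $\fd(f_{\tau_a},f_{\tau_b})=\fd(\rho_a,\rho_b)\in J_i$. Hence the sextuple is correct on $J_i$ as well.
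\end{proof}
This proves the proposition.
\end{proof}

\section{Undecidability and classification}

The intervals $J_i$ were chosen with no regard to definability. However, the alternation between $\Delta_1$ and $\Delta_3$ recovers all that we need of them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $r$, and take as parameters $\bar w=(t_1,\dots,t_6,e,b)$. Let $Z$ be the set of $z\in\Delta_3$ such that $(\Delta_1\cup\Delta_3)\cap(z,e)$ is nonempty and its least element lies in $\Delta_1$. For $z\in Z$ put
\[
d(z)=\min\{u\in\Delta_2\mid u>z\}-\min\{u\in\Delta_1\mid u>z\},
\]
with $d(z)=0$ if this is undefined or negative. Let $U=\{z\in Z\mid z\leq b\}$. These objects are definable uniformly in $\bar w$, and $U$ is always finite.

Call $z\in Z\setminus U$ a \emph{comma} if $d(z)<d(u)$ for all $u\in U$. Say that $z$ \emph{names} $u\in U$ if $d(u)<d(z)$ and no $u'\in U$ satisfies $d(u)<d(u')<d(z)$. Let $\delta$ define $U$. Let $\psi(u_1,\dots,u_r,\bar w)$ say that for some comma, the next $r$ elements of $Z$ name $u_1,\dots,u_r$ in this order.

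Given $R\subseteq\{1,\dots,v\}^r$, let $c_1,\dots,c_m$ be the sequence $2,4,\dots,2v$ followed, for each $(i_1,\dots,i_r)\in R$, by
\[
1,\ 2i_1+1,\ \dots,\ 2i_r+1.
\]
Take $t_1,\dots,t_6$ from Proposition \ref{prop:main}, and let $[0,e)$ be the union of the $J_i$. Then $Z=\{z_1<\dots<z_m\}$, where $z_j=\max(\Delta_3\cap J_{2j-1})$, and $d(z_j)=d_j$. Put $b=z_v$. The commas are the $z_j$ with $c_j=1$. If $c_j=2i+1$ with $i\geq1$, then $z_j$ names $z_i$ and nothing else. So $i\mapsto z_i$ is an isomorphism from $(\{1,\dots,v\},R)$ onto the structure defined by $\delta$ and $\psi$.

Now let $r=2$. A sentence in one binary relation symbol has a finite model if and only if it holds, for some $\bar w$ with $U\neq\emptyset$, in the structure defined by $\delta$ and $\psi$. The latter condition is a sentence about $(\Nn,+,X)$, computable from the given one. Finite satisfiability is undecidable by Trakhtenbrot's theorem \cite[Chapter 9]{Lib}, so $\Th(\Nn,+,X)$ is undecidable.

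Finally, the $r$-independence property asks for one formula whose instances cut out all subsets of arbitrarily large $r$-dimensional grids. For each $k$, define the $(r+1)$-ary relation ``$(j_1,\dots,j_r)\in S$'' between subsets $S\subseteq\{1,\dots,k\}^r$ and elements $j_1,\dots,j_r\leq k$. The corresponding formula $\psi$ is as required, with $\bar w$ and the code of $S$ as the varying parameters.
\end{proof}

\begin{rem}\label{rem:families}
Let $\chi(u,\bar y)$ be a formula in any expansion of $(\Nn,+)$, and let $p_\chi(L)$ count the words of length $L$ that are factors of some set $\chi(\Nn,\bar b)$. The proofs above apply unchanged to these words, with each $t_a$ replaced by a pair $(t_a,\bar b_a)$. So in every expansion of Presburger arithmetic with a decidable theory, every formula satisfies $p_\chi(L)\leq\exp(L^{o(1)})$.
\end{rem}

We turn to sets of primes. The plan is to show that each factor with many ones occurs rarely, so that there must be many different factors. The following estimate is the argument of Gallagher's larger sieve \cite{Gal}.

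\begin{lem}\label{lem:larger}
Let $y\geq6$, let $Q$ be a set of primes in $(y/2,y]$, and let $F\subseteq[0,L)$ have at least $y$ elements. Write $\nu(q)$ for the number of residue classes modulo $q$ that meet $F$. Then
\[
\sum_{q\in Q}\frac{\nu(q)}{q}\geq\frac{|Q|^2}{y(1+\log L)}.
\]
\end{lem}

\begin{proof}
Let $n=|F|$. By Cauchy--Schwarz, at least $n^2/\nu(q)-n$ ordered pairs of distinct elements of $F$ are congruent modulo $q$. A positive integer below $L$ has at most $\log L$ prime divisors in $Q$. Summing over $q$ gives
\[
\sum_{q\in Q}\frac1{\nu(q)}\leq\log L+\frac{|Q|}{n}\leq1+\log L.
\]
By Cauchy--Schwarz again, $\sum_q\nu(q)\geq|Q|^2/(1+\log L)$. As $q\leq y$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sifted}]
We verify $\star_X$ with $\varepsilon=1/2$. Fix $K\geq1$, put $\delta=1/(10K)$, and take a large $x$ as in the hypothesis. Put
\[
\lambda=(\log x)^{\delta},\qquad y=\tfrac14\log x,\qquad n=\lceil y\rceil,\qquad L=\lceil4ne^{\lambda}\rceil.
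\]
Then $1+\log L\leq2\lambda$. Let $u_1<\dots<u_T$ list $X\cap(y,x]$, so that $T\geq xe^{-\lambda}/2$. The differences $u_{i+n-1}-u_i$ sum to at most $nx$, so at most $xe^{-\lambda}/4$ of them are $\geq L$. Hence for at least $xe^{-\lambda}/5$ indices $i$, the factor running from $u_i$ to $u_{i+n-1}$ has length at most $L$. It has exactly $n$ ones.

Fix one such factor, and let $F\subseteq[0,L)$ be its set of ones. We count the $t\in(y,x]$ with $t+F\subseteq X$. Let $Q$ be the set of primes $q\equiv3\pmod4$ in $(y/2,y]$, so that $|Q|\geq y/(5\log y)$. If $u>y$ is a prime or a sum of two squares, and $q\in Q$ divides $u$, then $q^2$ divides $u$. So for each $q\in Q$, the number $t$ avoids at least $(q-1)\nu(q)$ classes modulo $q^2$. Also $\prod_{q\in Q}q^2\leq16^y\leq x$. By the Chinese remainder theorem and Lemma \ref{lem:larger}, the number of $t$ is at most
\[
2x\exp\Bigl(-\frac12\sum_{q\in Q}\frac{\nu(q)}q\Bigr)\leq2x\exp\Bigl(-\frac{y}{100\lambda(\log y)^2}\Bigr)\leq2x\exp\left(-(\log x)^{4/5}\right).
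\]
Therefore $\log p_X(L,n)\geq(\log x)^{4/5}-\lambda-\log10$. For large $x$ this exceeds $n^{1/2}+(\log L)^K$, because $(\log L)^K\leq2^K(\log x)^{1/10}$.
\end{proof}

The proof used the density of $X$ only to find many clusters of its elements. Clusters can also exist in sets that are thinner by a power of $x$.

\begin{prop}\label{prop:digits}
Let $X$ be the set of primes whose decimal expansion omits a given digit. Then $p_X(L)\geq\exp(L^{1/12})$ for infinitely many $L$, and so $\Th(\Nn,+,X)$ is undecidable.
\end{prop}

\begin{proof}
Let $x=10^k$ with $k$ large. Maynard \cite[Theorem 1.1]{May} proved that $|X\cap[0,x)|\gg9^k/k$. Let $j$ be least with $9^j\geq k^{10}$, and put $L=10^j$ and $y=k^8$. Then $y<L\leq k^{11}$.

The set $X\cap[0,x)$ meets $O(9^{k-j})$ of the blocks $[aL,(a+1)L)$, and has $O(9^j)$ elements in each. Blocks with fewer than $y$ elements of $X$ account for $O(9^k/k^2)$ elements. So $\gg9^k/k^{11}$ blocks contain at least $y$ elements of $X$. In particular, at least $x^{0.95}$ blocks with $a\geq1$ do.

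Let $F\subseteq[0,L)$ be the set of ones of the factor on one of these blocks, and let $Q$ consist of all primes in $(y/2,y]$. If $t\in(y,x]$ and $t+F\subseteq\Pp$, then $t$ avoids $\nu(q)<q$ classes modulo each $q\in Q$. By the large sieve \cite[Theorem 7.14]{IK}, there are at most $2x/S$ such $t$, where
\[
S=\sum_d\prod_{q\mid d}\frac{\nu(q)}{q-\nu(q)}
\]
and $d\leq\sqrt x$ runs over products of distinct primes from $Q$. By Lemma \ref{lem:larger}, $\mu=\sum_q\nu(q)/q\gg y/(\log y)^3$. Keep only the $d$ with exactly $r=\lfloor\log x/(2\log y)\rfloor\leq k$ prime factors. As each $\nu(q)/q$ is at most $1$,
\[
S\geq\frac{(\mu-r)^r}{r!}\geq k^{6r}=y^{3r/4}\geq x^{1/3}.
\]
Thus each factor occurs on at most $2x^{2/3}$ of our blocks, and $p_X(L)\geq x^{1/4}\geq\exp(L^{1/12})$.
\end{proof}

\section{Multiplication}

So far we have coded finite structures up to isomorphism. To define multiplication we must code finite sets of numbers exactly. The number-theoretic input is the classical upper bound sieve for prime tuples, with $\varphi$ denoting Euler's function.

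\begin{fact}[see {\cite[Theorem 5.7]{HR}}]\label{fact:sieve}
Fix $m\geq1$. For large $x$ and $0=h_0<h_1<\dots<h_m\leq(\log x)^2$, the number of $t\leq x$ such that all the $t+h_i$ are prime is
\[
\ll_m\Psi(\bar h)\frac{x}{(\log x)^{m+1}},\qquad\text{where}\quad\Psi(\bar h)=\prod_{i<j}\Bigl(\frac{h_j-h_i}{\varphi(h_j-h_i)}\Bigr)^{m}.
\]
\end{fact}

Here $\Psi(\bar h)$ is an upper bound for the singular series. The standard estimate $\sum_{n\leq L}(n/\varphi(n))^A\ll_AL$ and H\"older's inequality give
\begin{equation}\label{eq:meansquare}
\sum_{0<h_1<\dots<h_m\leq L}\Psi(\bar h)^2\ll_mL^m.
\end{equation}

For $Y\subseteq\Pp$ let $\bar d(Y)=\limsup_{x\to\infty}|Y\cap[1,x]|\log x/x$. A \emph{run} of $Y$ is a tuple $\bar h=(h_1,\dots,h_m)$ such that, for some $t$, the numbers $t<t+h_1<\dots<t+h_m$ are consecutive elements of $Y$. We say that the run \emph{starts} at $t$. It is \emph{$V$-spaced} if $h_j-h_{j-1}>V$ for all $j$, where $h_0=0$. Let $\Gamma_m(Y)$ be the set of $\bar w\in\Zz^m$ which, for every $V$, are the difference of two $V$-spaced runs of $Y$. This set is symmetric.

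\begin{lem}\label{lem:recurrence}
For $\alpha>0$ and $m\geq1$ there is $r=r(\alpha,m)$ with the following property. If $Y\subseteq\Pp$, $\bar d(Y)>\alpha$ and $\bar w_0,\dots,\bar w_r\in\Zz^m$, then $\bar w_i-\bar w_j\in\Gamma_m(Y)$ for some $i\neq j$. In particular $0\in\Gamma_m(Y)$.
\end{lem}

\begin{proof}
Take a large $x$ for which $Y\cap[1,x]=\{y_1<\dots<y_T\}$ has $T\geq\alpha x/\log x$ elements, and put $L=\lceil2m\log x/\alpha\rceil$. The differences $y_{i+m}-y_i$ sum to at most $mx$, so at least $T/3$ of them are at most $L$. Let $\cH\subseteq[1,L]^m$ be the set of runs that arise in this way. By Cauchy--Schwarz, Fact \ref{fact:sieve} and \eqref{eq:meansquare},
\[
T^2\ll_m|\cH|\,\frac{x^2L^m}{(\log x)^{2m+2}}.
\]
Hence $|\cH|\geq\gamma L^m$, where $\gamma>0$ depends only on $\alpha$ and $m$. Let $r=\lceil4/\gamma\rceil$.

Fix $V$ and the $\bar w_i$, and let $x$ be large in terms of them. At most $mVL^{m-1}$ members of $\cH$ fail to be $V$-spaced, so the others form a set $\cH'$ of size at least $\gamma L^m/2$. The $r+1$ translates $\cH'+\bar w_i$ lie in a box with at most $2L^m$ points, so two of them meet. Thus some $\bar w_i-\bar w_j$ with $i\neq j$ is a difference of two $V$-spaced runs. One pair $(i,j)$ works for infinitely many $V$, and hence for all $V$.
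\end{proof}

We use this lemma twice. With $m$ large it codes sequences up to a bounded error, which we remove by rounding to a nearby element of $X$. With $m=1$ it shows that the elements we can round to generate enough integers.

Fix $X\subseteq\Pp$ with $\bar d(X)>\alpha>0$. Given parameters $t,t',e$, let $I=\{u\mid0<u\leq e,\ t+u\in X\}$. For $u\in I$ put
\[
v(u)=\min\{v\in\Nn\mid t'+u+v\in X\},\qquad\Phi(u)=\min\{p\in X\mid p\geq v(u)\}.
\]
The set $I$ and the function $\Phi$ are definable uniformly in the parameters. We say that $(t,t',e)$ \emph{codes} the sequence of values of $\Phi$ on $I$, taken in the order of $I$. For $E\in\Nn$ let
\[
X_E=\{p\in X\mid p>2E\text{ and }X\cap[p-2E,p)=\emptyset\}.
\]
By Fact \ref{fact:sieve} with $m=1$, only $O_E(x/(\log x)^2)$ elements of $X\cap[1,x]$ lie outside $X_E$. So $\bar d(X_E)>\alpha$ for every $E$.

\begin{lem}\label{lem:code}
For every $m$ there is $E$ such that every sequence $p_1,\dots,p_m$ of elements of $X_E$ is coded.
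\end{lem}

\begin{proof}
Choose a maximal set $W\subseteq\Zz^m$ in which no two distinct elements differ by a member of $\Gamma_m(X)$. By Lemma \ref{lem:recurrence} it is finite, and by maximality $\Zz^m=W+\Gamma_m(X)$. Let $E$ bound the absolute values of the coordinates of the elements of $W$.

Given $p_1,\dots,p_m\in X_E$, approximate the vector $(p_j-E)_j$ to get $\bar v\in\Gamma_m(X)$ with $p_j-2E\leq v_j\leq p_j$ for all $j$. In particular $v_j>0$. Let $V=\max_jv_j$, and take $V$-spaced runs $\bar h$ and $\bar h'=\bar h+\bar v$, starting at $t$ and $t'$ respectively. Put $e=h_m$. Then $I=\{h_1,\dots,h_m\}$. By the spacing, $h'_{j-1}<h_j\leq h'_j$, so $v(h_j)=v_j$. Since $p_j\in X_E$, we get $\Phi(h_j)=p_j$.
\end{proof}

\begin{lem}\label{lem:sums}
Let $r=r(\alpha,1)$. If $Y\subseteq\Pp$ and $\bar d(Y)>\alpha$, then every multiple of $r!$ is an alternating sum $p_1-p_2+\dots-p_{8r}$ of elements of $Y$.
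\end{lem}

\begin{proof}
Let $\Gamma=\Gamma_1(Y)$. Applying Lemma \ref{lem:recurrence} to $0,1,\dots,r$, we see that $\Gamma$ contains an integer between $1$ and $r$. So every multiple of $r!$ is a sum of elements of $\Gamma$. Take a shortest such sum. If it had $2r$ or more terms, then two of its partial sums of lengths $0,2,\dots,2r$ would differ by an element of $\Gamma$, and we could shorten it. After padding with zeros, it therefore has exactly $2r$ terms. Each element of $\Gamma$ is a difference of two gaps of $Y$, and so is an alternating sum of four elements of $Y$.
\end{proof}

The point is that $r$ does not depend on $E$ when we take $Y=X_E$.

\begin{proof}[Proof of Theorem \ref{thm:mult}(1)]
Let $r=r(\alpha,1)$. Let $S(t,t',e,p^*)$ be the set of $n\in\Nn$ for which there is $u\in I$ such that $\Phi(u)=p^*$, and the values of $\Phi$ at the next $8r$ elements of $I$ have alternating sum $r!\,n$. These sets are uniformly definable.

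Every finite nonempty $S\subseteq\Nn$ has this form. Indeed, let $E$ be given by Lemma \ref{lem:code} for $m=(8r+1)|S|$. For each $n\in S$, use Lemma \ref{lem:sums} to write $r!\,n$ as an alternating sum of $8r$ elements of $X_E$. Choose $p^*\in X_E$ different from all of these. List the representations one after another, each preceded by $p^*$, and code the resulting sequence.

We may thus quantify over finite sets. For $a\geq1$, we have $a\mid b$ if and only if $b$ lies in a set $S$ of our family such that every nonzero $n\in S$ satisfies $n\geq a$ and $n-a\in S$. So divisibility is definable. The least positive common multiple of $a$ and $a+1$ is $a^2+a$, which defines squaring. Finally, $2ab=(a+b)^2-a^2-b^2$.
\end{proof}

It remains to show that the density condition is optimal. The argument is of Feferman--Vaught type.

\begin{proof}[Proof of Theorem \ref{thm:mult}(2)]
We choose $Q_1<x_1<Q_2<x_2<\cdots$, with $Q_1=2$ and $Q_k\mid Q_{k+1}$, and put
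\[
X=\bigcup_k\{p\in\Pp\mid Q_k<p\leq x_k,\ p\equiv1\ (\mathrm{mod}\ Q_k)\}.
\]
Given $Q_k$, the prime number theorem in arithmetic progressions lets us take $x_k$ so large that
\[
|X\cap[1,x_k]|\geq\frac{\pi(x_k)}{2\varphi(Q_k)}\geq\eta(x_k)\pi(x_k).
\]

Fix $k$ and let $Q=Q_k$. Every element of $X$ which is at least $Q$ is $1$ modulo $Q$. Write each $u\in\Nn$ as $Qu^++u^-$ with $0\leq u^-<Q$. Call a set of tuples a \emph{rectangle} if it has the form $\{\bar u\mid\bar u^-\in A,\ \bar u^+\in B\}$ for some sets $A$ and $B$.

We claim that each formula defines a union of at most $C$ rectangles, where $C$ depends on the formula but not on $k$. Equality is a rectangle. The relation $u+v=w$ is a union of two rectangles, according to whether there is a carry. The set $X$ is the union of the rectangle ``$u^+=0$ and $u^-\in X$'' and the rectangle ``$u^-=1$ and $Qu^++1\in X$''. The complement of a union of $C$ rectangles is a union of at most $2^C$ rectangles, and a projection of a rectangle is a rectangle. So the claim follows by induction on formulas. Fixing some of the variables shows that it holds with parameters too.

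Suppose that the graph of multiplication is definable, and consider the triples $(a,Q,aQ)$ for $0\leq a<Q$. Their low parts are $(a,0,0)$ and their high parts are $(0,1,a)$. A rectangle containing the triples for $a$ and $a'$ also contains $(a,Q,a'Q)$. If it lies inside the graph, this forces $a=a'$. Hence $C\geq Q_k$ for all $k$, which is impossible.
\end{proof}

\end{document}
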